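\documentclass[reqno,11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\mi}{\mathsf{i}}
\newcommand{\me}{\mathsf{e}}
\newcommand{\mb}{\mathsf{b}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ww}{\mathfrak{w}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[The two-fluid Euler--Maxwell system in $2D$]{The two-fluid Euler--Maxwell system:\\ global solutions in $2D$}
\author{Claude}
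\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the full Euler--Maxwell system for ions and electrons in the plane, without dissipation. We prove that small, smooth, localized, irrotational perturbations of a constant neutral state are global and scatter. The masses, charges and barotropic pressure laws are arbitrary, as long as the two sound speeds are positive, distinct and smaller than the speed of light. The same holds in a constant magnetic field, which need not be small, for generic parameters such that the magnetosonic speed is below the electron sound speed.

The system has large resonant sets, and some of the resonances are quasilinear. The proof combines scale-critical trilinear estimates, which require no separation of the space-time resonances, with an energy method based on the conservation of wave action and of angular momentum.
\end{abstract}

\maketitle
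\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In the two-fluid description of a plasma, the ions and the electrons are compressible gases coupled through Maxwell's equations. A neutral gas forms singularities from arbitrarily small smooth data \cite{Si}. In a plasma the field makes sound waves dispersive, and Guo \cite{Gu} discovered that this can prevent shocks. In three dimensions his result for the electron Euler--Poisson system was extended to the ion Euler--Poisson system \cite{GuPa} and to the one-fluid Euler--Maxwell system \cite{GeMa,IoPa2}. The full two-fluid system was then treated by Guo--Ionescu--Pausader \cite{GIP}.

In two dimensions the decay of linear waves is not integrable in time, and only reduced models have been treated. The electron Euler--Poisson system was analyzed in \cite{IoPa1,LiWu}, and the ion Euler--Poisson system more recently; see the account in \cite{EJW}. The work closest to ours is that of Deng--Ionescu--Pausader \cite{DIP}, who constructed global solutions of the Euler--Maxwell system with immobile ions.

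In this paper we treat the full two-fluid system in the plane. We also allow a constant background magnetic field. To our knowledge, global stability of a magnetized equilibrium of the Euler--Maxwell system was previously known, in any dimension, only in the presence of dissipation, as in \cite{Pe}.

\subsection{The two-fluid Euler--Maxwell system in 2D and the Main Theorem}

We write $X^\perp=(-X_2,X_1)$, $\curl X=\partial_1X_2-\partial_2X_1$, and $\Omega=x_1\partial_2-x_2\partial_1$. The speed of light is $1$. At equilibrium the species $s\in\{\mi,\me\}$ has mass density $M_s>0$ and charge-to-mass ratio $\alpha_s\neq0$, with $M_\mi\alpha_\mi+M_\me\alpha_\me=0$. The equilibrium magnetic field is normal to the plane and has strength $B_0\in\R$. The relative density perturbations $\rho_s$, the velocities $u_s$, the electric field $E$ and the magnetic perturbation $b$ satisfy
\begin{equation}\label{EM}
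\begin{cases}
\partial_t\rho_s+\dv((1+\rho_s)u_s)=0,\\
\partial_tu_s+u_s\cdot\nabla u_s+\nabla\mathfrak h_s(\rho_s)=\alpha_s\big(E-(B_0+b)u_s^\perp\big),\\
\partial_tb+\curl E=0,\\
\partial_tE+\nabla^\perp b=-\sum_sM_s\alpha_s(1+\rho_s)u_s.
\end{cases}
\end{equation}
The enthalpies $\mathfrak h_s$ are smooth near $0$, and we always assume
\begin{equation}\label{speeds}
\mathfrak h_s(0)=0,\qquad \mathfrak h_s'(0)=c_s^2,\qquad 0<c_\mi<c_\me<1.
\end{equation}
The two species are distinguished only by this ordering. We impose the constraints
\begin{equation}\label{constr}
\dv E=\sum_sM_s\alpha_s\rho_s,\qquad \curl u_s+\alpha_sb=\alpha_sB_0\rho_s,
\end{equation}
which are preserved by the flow. The second says that the potential vorticity of each fluid keeps its equilibrium value. For $B_0=0$ it is the irrotationality condition of \cite{GIP,DIP}.

Let $\omega_s=\alpha_sM_s^{1/2}$, $\beta_s=\alpha_sB_0$, $c_\mb=1$, and $\mathbf C=\mathrm{diag}(c_\mi,c_\me,c_\mb)$. Let $Q$ be the symmetric matrix of the form
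\begin{equation}\label{Qdef}
Q(X)=(\omega_\mi X_\mi+\omega_\me X_\me)^2+\sum_{s}(\omega_sX_\mb+\beta_sX_s)^2,\qquad X=(X_\mi,X_\me,X_\mb).
\end{equation}
The linearized system has three dispersion relations $\lambda_\mi(r)<\lambda_\me(r)<\lambda_\mb(r)$, $r=|\xi|>0$, whose squares are the eigenvalues of $r^2\mathbf C^2+Q$. For $B_0=0$ they describe ion sound, Langmuir waves and light. Long waves on the lowest branch travel at the magnetosonic speed $c_*$, where
\[
c_*^2=\frac{M_\mi c_\mi^2+M_\me c_\me^2+B_0^2}{M_\mi+M_\me+B_0^2}.
\]

\begin{definition}\label{nondeg}
The equilibrium is \emph{nondegenerate} if the following hold.
\begin{itemize}
\item[(N1)] $c_*<c_\me$.
\item[(N2)] There are no $r_1,r_2>0$ and $\sigma,\mu,\nu\in\{\mi,\me,\mb\}$ such that
\[
\lambda_\sigma(r_1+r_2)=\lambda_\mu(r_1)+\lambda_\nu(r_2)\quad\text{and}\quad\lambda'_\sigma(r_1+r_2)=\lambda'_\mu(r_1)=\lambda'_\nu(r_2).
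\]
\item[(N3)] $\lambda_\mb(0)\ne2\lambda_\me(0)$, and $\lambda_\sigma''(r)\neq0$ whenever $r>0$ and $\lambda'_\sigma(r)=c_*$.
\end{itemize}
\end{definition}

\begin{theorem}\label{main}
Assume \eqref{speeds}, and assume that $B_0=0$ or, more generally, that the equilibrium is nondegenerate. Then there are $N_0\in\mathbb N$ and $\overline\eps>0$ with the following property. Suppose that $U_0=(\rho_\mi,u_\mi,\rho_\me,u_\me,E,b)(0)$ satisfies \eqref{constr} and
\[
\eps_0:=\sum_{|\gamma|+k\leq N_0}\|\jb x\partial_x^\gamma\Omega^kU_0\|_{L^2(\R^2)}\leq\overline\eps .
\]
Then \eqref{EM} has a unique global solution $U\in C([0,\infty):H^{N_0}(\R^2))$ with data $U_0$, and
\[
\sup_{t\geq0}\Big[\|U(t)\|_{H^{N_0-3}}+\log^{10}(2+t)\|U(t)\|_{W^{10,\infty}}\Big]+\Big(\int_0^\infty\|U(t)\|^2_{W^{10,\infty}}\,dt\Big)^{1/2}\lesssim\eps_0 .
\]
Moreover, $\|U(t)-U_{lin}(t)\|_{H^{N_0-4}}\to0$ as $t\to\infty$ for a solution $U_{lin}$ of the linearized system.
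\end{theorem}

\begin{proposition}\label{generic}
Assume \eqref{speeds}.

(i) Every equilibrium with $B_0=0$ is nondegenerate.

(ii) Fix $M_s,\alpha_s$, and fix $B_0$ outside a certain finite set. Then the equilibrium is nondegenerate for all $(c_\mi,c_\me)$ outside an algebraic curve that satisfy $B_0^2(1-c_\me^2)<M_\mi(c_\me^2-c_\mi^2)$.
\end{proposition}

The last inequality is (N1). Unlike \cite{GIP}, we do not need the mass ratio to be small. On the other hand, the pointwise decay we prove is much weaker than the rate obtained in \cite{DIP} for one fluid, and we do not expect it to be optimal. We make no claim about degenerate equilibria.

\subsection{Challenges and main ingredients}

The motion of the ions creates two difficulties that are absent from \cite{DIP}.
\begin{itemize}
\item There are many more resonances, some of them at zero frequency. The analysis in \cite{DIP} uses that the space-time resonances are nondegenerate and that their outputs are separated from their inputs. We have no such information for general parameters.
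\item An electron wave of arbitrarily high frequency resonates with ion waves of bounded frequency, and this interaction is quasilinear. In \cite{DIP}, and also in \cite{DIPP}, the energy estimate relies on a gain of derivatives on the resonant set. Here the Sobolev energy has no such gain.
\end{itemize}

\subsubsection{Energy estimates}
A resonant ion wave changes the frequency $\xi$ of an electron wave packet, but it leaves two other quantities almost unchanged. The first is the wave action, that is, energy divided by frequency. This classical principle \cite{BrGa} appears as an exact cancellation in suitable variables. The second is the angular momentum $\ell=x\wedge\xi$, because the ion wave is almost radial. By (N1) the resonance occurs only when the packet crosses the ion wave obliquely, and then $|\ell|\approx|x||\xi|$. We therefore measure the wave action with a power of the weight $(1+|\xi|^2+\ell^2)^{1/2}$. The resonant terms then gain a factor $\jb x^{-1}$, and a Morawetz estimate controls them. The tools are normal forms \cite{Sh}, Klainerman's identity for the null form $Q_{12}$ \cite{Kl}, and a multiplier of the kind used in \cite{MeSo}.

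\subsubsection{Dispersive analysis}
In the same variables the trilinear interactions are bounded on $L^2$, up to powers of $\log t$, as soon as one factor is almost radial (Lemma \ref{critical}). This needs only (N2) and (N3), and space-time resonances of any order are allowed. If that factor is also localized we gain a power of $t$ (Lemma \ref{gain}). Here we use the function $\Upsilon$ introduced in \cite{DIP}. We then propagate a logarithmic rate of convergence of the profile, in place of a weighted norm. We work in the space $V^2$, as in \cite{HHK}. Angular regularity was used to control resonances in three dimensions in \cite{De}, and together with $V^2$ in \cite{CaHe}.

To combine the two parts we need $V^2$ bounds at the top order of regularity, where the equation is not perturbative. We obtain them, with a loss of finitely many derivatives, by a stopping time argument (Lemma \ref{subdiv}).

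\subsection{Organization of the paper}
Section \ref{setup} introduces the variables and the bootstrap proposition. Section \ref{lemmas} contains the linear and trilinear estimates. Sections \ref{en1} and \ref{en2} contain the energy estimates, and section \ref{disp} closes the bootstrap. Section \ref{phases}, which is independent of these estimates, proves Proposition \ref{generic} and the facts we need about the phases.

\section{Function spaces and the main proposition}\label{setup}

Until section \ref{phases} the equilibrium is nondegenerate. The constants $C,C_1,c,K_0$ depend only on the equilibrium, and $C$ may change from line to line. We fix integers $A$ and $N$ much larger than all of these, and set $N_0=N+2$, $N_1=99N/100$, $N_2=N/10$. Implicit constants may also depend on $A$, $N$ and $\mathfrak h_s$.

\subsection{Hamiltonian form and dispersive variables}

The next lemma is proved in section \ref{phases}.

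\begin{lemma}\label{lambda}
The functions $\lambda_\sigma$ are semialgebraic, and $0<\lambda_\mi<\lambda_\me<\lambda_\mb$ on $(0,\infty)$. The functions $\lambda_\me,\lambda_\mb$ extend to positive even analytic functions on $\R$. The function $\lambda_\mi$ extends to an odd analytic function, with $\lambda_\mi'(0)=c_*$ and $\lambda_\mi'''(0)<0$. For $r>0$,
\begin{equation}\label{lam1}
\lambda_\sigma(r)\lambda'_\sigma(r)\approx r,\qquad 0<\lambda'_\sigma(r)<\min(1,\lambda_\sigma(r)/r).
\end{equation}
For large $r$ there is a convergent expansion
\begin{equation}\label{lam2}
\lambda_\sigma(r)=c_\sigma r+\kappa_\sigma r^{-1}+O(r^{-3}),\qquad\kappa_\sigma>0.
\end{equation}
The real unit eigenvectors $z_\sigma(r)$ can be chosen analytic in $r^2\geq0$, and analytic in $r^{-2}$ at infinity, where they tend to the coordinate vectors.
\end{lemma}

In particular $\lambda_\sigma(r)/r$ decreases strictly to $c_\sigma$, so $\lambda_\sigma$ is strictly subadditive.

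From now on $U=(\tilde\rho_\mi,\tilde u_\mi,\tilde\rho_\me,\tilde u_\me,E,b)$, where $\tilde\rho_s=c_sM_s^{1/2}\rho_s$ and $\tilde u_s=M_s^{1/2}u_s$. The energy density is
\[
\sum_sM_s\Big[\frac{(1+\rho_s)|u_s|^2}2+\int_0^{\rho_s}\mathfrak h_s\Big]+\frac{|E|^2+b^2}2=\frac{|U|^2}2+G(U).
\]
The function $G$ vanishes to third order at $0$ and does not depend on $(E,b)$. Since $u\cdot\nabla u=\nabla|u|^2/2+(\curl u)u^\perp$, under \eqref{constr} the system becomes
\begin{equation}\label{ham}
\partial_tU=\mathcal J\big(U+\nabla G(U)\big),
\end{equation}
where $\mathcal J$ is the skew-adjoint operator
\[
\mathcal JU=\Big(\big(-c_s\dv\tilde u_s,\ -c_s\nabla\tilde\rho_s-\beta_s\tilde u_s^\perp+\omega_sE\big)_{s=\mi,\me},\ -\nabla^\perp b-\sum_s\omega_s\tilde u_s,\ -\curl E\Big).
\]
The constraints are linear and hold on the range of $\mathcal J$. At the frequency $\xi=(r,0)$, $r>0$, their solutions are parametrized by $X,Y\in\mathbb C^3$:
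\[
\tilde\rho_s=-irc_sX_s,\quad\tilde u_s=(Y_s,-\beta_sX_s-\omega_sX_\mb),\quad E=(-\omega_\mi X_\mi-\omega_\me X_\me,-Y_\mb),\quad b=irX_\mb.
\]
In these coordinates $|U|^2=|Y|^2+\jb{(r^2\mathbf C^2+Q)X,X}$, and $\mathcal J$ maps $(X,Y)$ to $(Y,-(r^2\mathbf C^2+Q)X)$.

Let the indices $\sigma,\mu,\nu$ range over $\{\pm\mi,\pm\me,\pm\mb\}$. Let $\iota_\sigma$ be the sign of $\sigma$, let $\lambda_\sigma,c_\sigma,z_\sigma$ be independent of this sign, and set $\Lambda_\sigma(\xi)=\iota_\sigma\lambda_\sigma(|\xi|)$. Taking $(X,Y)=2^{-1/2}(iz_\sigma/\Lambda_\sigma,z_\sigma)$ and rotating, we obtain an orthonormal basis $p_\sigma(\xi)$ of the constraint space with $\mathcal J(\xi)p_\sigma=-i\Lambda_\sigma p_\sigma$.

By Lemma \ref{lambda}, and since $Qz_\mi(0)=0$, we have $|\partial^\gamma p_\sigma|\lesssim|\xi|^{-|\gamma|}$. For $|\xi|\geq1$, $p_\sigma$ differs by a symbol of order $-1$ from a function $p_\sigma^\infty$ homogeneous of degree $0$. The vectors $p^\infty_{\pm\mb}$ have only $(E,b)$ components. We define
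\[
a_\sigma=\lambda_\sigma^{-1/2}p_\sigma(D)^*U,\qquad\B_\sigma=\lambda_\sigma^{1/2}p_\sigma(D),\qquad U=\B a=\sum_\sigma\B_\sigma a_\sigma .
\]
Thus $\|a\|_{L^2}^2$ is a multiple of the wave action, and \eqref{ham} becomes
\begin{equation}\label{aeq}
(\partial_t+i\Lambda_\sigma)a_\sigma=-i\iota_\sigma\B_\sigma^*\nabla G(\B a).
\end{equation}

\subsection{Notation and norms}

Let $R_\theta$ be the rotation by $\theta\in\mathbb T$. Then $R_\theta^{-1}U(R_\theta x)$ is again a solution, with dispersive variables $a(R_\theta x)$. We regard this family as a single function on $\R^2\times\mathbb T$, and \emph{all norms below are taken on $\R^2\times\mathbb T$}. We call $f$ \emph{equivariant} if $\partial_\theta f=\Omega f$. The functions $a_\sigma$ are equivariant.

Frequencies are denoted by $\Xi=(\xi,\ell)$ and $\zeta=(\eta,n)$, where $\ell,n$ are dual to $\theta$. We use
\[
K=\jb\xi,\qquad\Gamma=\jb\Xi
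\]
both as weights and as Fourier multipliers. Let $P_k$, $k\in\mathbb Z$, be radial Littlewood--Paley projections in $x$, and let $S_0=P_{\leq0}$ and $S_k=P_k$ for $k\geq1$. Let $\Pi_n$ be the projection on $e^{in\theta}$. If $f$ is equivariant, then $|\Pi_nf|$ and $|\widehat{\Pi_nf}|$ are radial.

A \emph{free wave} is a function $e^{-it\Lambda_\sigma}f$, and a \emph{modulated wave} is $e^{it\tau}$ times a free wave. The \emph{profile} of $u$ is $f(t)=e^{it\Lambda_\sigma}u(t)$, where $\sigma$ is determined by the context. For an interval $J$ let
\[
[u]_J^2=\sup_{t_0<t_1<\dots\in J}\sum_j\|f(t_{j+1})-f(t_j)\|_{L^2}^2,\qquad\|u\|_{V(J)}=\sup_J\|u\|_{L^2}+[u]_J.
\]
If $I$ is divided into $L$ intervals $J$, then
\begin{equation}\label{V1}
\sum_J[u]_J^2\leq[u]_I^2\leq\sum_J[u]_J^2+4L\sup_I\|u\|_{L^2}^2.
\end{equation}
If $(\partial_t+i\Lambda_\sigma)u=F$, then
\begin{equation}\label{V2}
[u]_J\lesssim\sup_{\|u'\|_{V(J)}\leq1}\Big|\int_J\jb{F,u'}\,dt\Big|,\qquad[u]_J^2\lesssim\int_J\|u\|_{L^2}\|F\|_{L^2}\,dt.
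\end{equation}
For the first bound, test with the step function formed by the increments of $f$. For the second, consider each increment separately, and distinguish whether or not $\|f\|_{L^2}$ stays above half of its maximum on that interval.

\subsection{The main bootstrap proposition}

\begin{proposition}\label{boot}
Let $U\in C([0,T_*]:H^{N_0})$ solve \eqref{ham} and \eqref{constr}. For $m\geq1$ let $I_m=[2^m-2,2^{m+1}-2]\cap[0,T_*]$. Assume that $a(0)\in H^{N_0}$, that $\|a(0)\|_{H^N}+\|\jb x^{1/4}a(0)\|_{L^2}\lesssim\eps_0\leq\eps_1\ll1$, and that
\begin{equation}\label{bootass}
\mathcal X:=\sup_{t\leq T_*}\|a(t)\|_{H^N}+\sup_m\big(m^{A+1}[a]_{I_m}+[\Gamma^{N_1}a]_{I_m}\big)\leq\eps_1 .
\end{equation}
Then $\mathcal X\lesssim\eps_0+\eps_1^{1+1/200}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{generic} (i) we may assume nondegeneracy. The system \eqref{ham} is symmetrized by $\mathrm{Id}+\nabla^2G(U)$. It is therefore locally well-posed in $H^{N_0}(\R^2\times\mathbb T)$, and the solution continues as long as $\|U\|_{W^{1,\infty}}$ stays small \cite{Ka}. Solutions of \eqref{EM} are unique for the same reason.

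The assumptions on $a(0)$ follow from two standard facts. The first is the Stein--Weiss inequality $\||x|^\gamma|D|^{-1/2}g\|_{L^2}\lesssim\||x|^{\gamma+1/2}g\|_{L^2}$ for $\gamma\in\{0,1/4\}$. The second is the boundedness of Mikhlin multipliers on $L^2(\jb x^{1/2}dx)$. By \eqref{aeq}, $a\in C(H^{N+1})\cap C^1(H^N)$, so $\mathcal X$ is continuous in $T_*$. Proposition \ref{boot} now gives a global solution with $\mathcal X\lesssim\eps_0$. The decay follows from \eqref{Wbound} below. The profile of $a$ is bounded in $H^N$ and converges in $L^2$, which gives scattering.
\end{proof}

Proposition \ref{boot} follows from Propositions \ref{energy} and \ref{dispprop}.

\section{Main lemmas}\label{lemmas}

We use the following facts about semialgebraic sets \cite{BCR}. They are stable under projection, and the fibers of a semialgebraic family have a bounded number of components. A planar semialgebraic set with empty interior lies in an algebraic curve. Finally:
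\begin{equation}\label{SA}
\text{a monotone semialgebraic $g:[2,\infty)\to(0,\infty)$ satisfies $P^{-C}\leq g(P)\leq P^C$.}
\end{equation}
We use \eqref{SA} to turn a constant obtained by compactness, at frequencies at most $P$, into a power of $P$.

\subsection{Linear estimates}

Let $|J|\leq2^m$ and $\|u\|_{V(J)}\leq1$, and extend $u$ by zero. Its profile satisfies $\int\|f(t+h)-f(t)\|_{L^2}^2\,dt\lesssim|h|$. A Littlewood--Paley decomposition of $f$ in time therefore gives $u=\sum_{L\geq2^{-m}}u_L$, with $L$ dyadic and
\begin{equation}\label{modul}
\|u_L\|_{L^2_tL^2}\lesssim L^{-1/2},\qquad u_L=\int_{|\tau|\lesssim L}e^{it\tau}e^{-it\Lambda_\sigma}f_{L,\tau}\,d\tau,\qquad\int\|f_{L,\tau}\|_{L^2}\,d\tau\lesssim1 .
\end{equation}
The partial sums are bounded in $L_t^\infty L^2$. Estimates for modulated waves thus \emph{transfer} to $V(J)$, at the cost of the number of values of $L$ that we keep. In a trilinear form whose norm at fixed time is at most $P$, the terms with some $L\geq2^mP^4$ contribute $O(P^{-1})$.

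\begin{lemma}\label{linear}
If $|J|\leq2^m$ and $u$ is equivariant, then
\begin{align}
\|\jb x^{-1/2}P_ku\|_{L^2(J:L^2)}&\lesssim m^2\|u\|_{V(J)}\qquad(k\geq-2),\label{LED}\\
\|\lambda_\sigma^{-1/2}P_k\Pi_nu\|_{L^2(J:L^\infty)}&\lesssim(m+|k|)^2\|u\|_{V(J)}.\label{Str}
\end{align}
\end{lemma}

\begin{proof}
Plancherel's theorem in $t$ and the trace estimate $\int_{|x|\leq R}|\int_{\mathbb S^1}e^{irx\cdot\omega}g\,d\omega|^2dx\lesssim Rr^{-1}\|g\|_{L^2}^2$ of \cite{AgHo} give
\begin{equation}\label{smooth}
\int_\R\|e^{-it\Lambda_\sigma}f\|^2_{L^2(|x|\leq R)}\,dt\lesssim R\,\|(\lambda_\sigma')^{-1/2}\widehat f\,\|_{L^2}^2 .
\end{equation}
Summing over dyadic $R\leq2^m$ gives \eqref{LED} for free waves, with the factor $m^{1/2}$.

Now let $u$ be a free wave at frequency $2^k$ with $|u|$ radial and unit norm. For $R\geq2^{-k}$,
\[
\sup_{R\leq|x|\leq2R}|u|^2\lesssim R^{-1}\int_{|x|\leq4R}\big(2^k|u|^2+2^{-k}|\nabla u|^2\big)\,dx .
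\]
On $|x|\leq2^{-k}$ we use the rescaled Sobolev inequality instead. By \eqref{smooth} each region contributes at most $C2^k/\lambda'_\sigma(2^k)\approx\lambda_\sigma(2^k)$ to $\int\|u\|_{L^\infty}^2dt$. For $|x|\geq2^m$ we have $|u|^2\lesssim2^{k-m}$. This gives \eqref{Str} for free waves, with the factor $(m+|k|)^{1/2}$. Both bounds transfer by \eqref{modul}; for $L\geq2^{2|k|}$ use the first bound there and Bernstein's inequality.
\end{proof}

\subsection{Trilinear estimates}\label{tri}

For a symbol $\mm(\zeta,\Xi)$, let $T_\mm(u_1,u_2)$ be the bilinear Fourier multiplier in which $u_1$ has frequency $\zeta$, $u_2$ has frequency $\Xi-\zeta/2$, and the output has frequency $\Xi+\zeta/2$. We normalize so that $T_1(u_1,u_2)=u_1u_2$. For $J\subset I_m$ let
\[
\TT_\mm(u_1,u_2,u_3)=\int_J\jb{T_\mm(u_1,u_2),u_3}\,dt,
\]
where $u_1,u_2,u_3$ belong to the modes $\mu,\nu,\sigma$. In this subsection $u_1=\Pi_nu_1$ is equivariant.

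After conjugating $u_3$, the spatial frequencies satisfy $\xi_1+\xi_2+\xi_3=0$. We write $\Lambda_1=\Lambda_\mu$, $\Lambda_2=\Lambda_\nu$, $\Lambda_3=-\Lambda_\sigma$, and
\[
r_j=|\xi_j|,\qquad\Phi=\sum_j\Lambda_j(r_j),\qquad\ww=\prod_j|\Lambda_j(r_j)|^{1/2}.
\]
Set $x_j=-r_j$ for the longest side of the triangle and $x_j=r_j$ for the other two. Then $d=x_1+x_2+x_3\in[0,\min r_j]$ vanishes exactly when the $\xi_j$ are collinear. Let $v_j=\partial\Phi/\partial x_j$ be the signed group speeds, and let
\[
\Theta=\sum_{\{j,k,l\}=\{1,2,3\}}|v_j|\big(|v_k-v_l|+|v_k|\,d/r_l\big).
\]
We prove in Lemma \ref{keyphase} that
\begin{equation}\label{key}
\ww^2\leq P^C(|\Phi|+\Theta)\qquad\text{if }0<r_j\leq2P,\ P\geq2.
\end{equation}

\begin{lemma}\label{critical}
Let $P\geq2$. Assume one of the following:

(i) $|\mm|\leq P\ww$, and $\mm$ is supported in $|\eta|+|\xi|\leq P$;

(ii) $\nu=\sigma=\pm\mb$, $|\mm|\leq P$, and $\mm$ is supported in $|\eta|\leq P$, $|\xi|\geq K_0\jb\eta$.

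\noindent Then $|\TT_\mm(u_1,u_2,u_3)|\lesssim P^Cm^4\prod_j\|u_j\|_{V(J)}$.
\end{lemma}

\begin{proof}
We take absolute values of the Fourier transforms and apply the Cauchy--Schwarz inequality in $\ell$. This reduces us to functions on $\R^2$.

Parametrize the triangle $(\xi_1,\xi_2,\xi_3)$ by its sides and a rotation. The Jacobian is a multiple of $r_1r_2r_3/\mathrm{Area}$, and $\mathrm{Area}\gtrsim(r_1r_2r_3d)^{1/2}$ by Heron's formula. If $|g_1|$ is radial and $\mathcal K\geq0$, the Cauchy--Schwarz inequality in the rotation gives
\begin{equation}\label{radial}
\int\mathcal K(r_1,r_2,r_3)\prod_j|g_j(\xi_j)|\,d\xi_1d\xi_2\lesssim\int\mathcal K\,d^{-1/2}\prod_jF_j(r_j)\,dr_1dr_2dr_3,
\end{equation}
where $F_j(r)^2=r\int_{\mathbb S^1}|g_j(r\omega)|^2d\omega$. We fix the longest side and localize to $d\approx D$. At fixed time such a piece has norm $O(P^CD^{1/2})$, so we may assume $D\geq(2^mP)^{-C}$. Decompose the $u_j$ as in \eqref{modul}. There are $O((m+\log P)^4)$ relevant choices of $(D,L_1,L_2,L_3)$, and it suffices to bound each piece by $P^C$. In case (i) we split the domain according to the largest term on the right of \eqref{key}.

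\textbf{Case 1: $|\mm|^2\leq P'|v_j||v_k-v_l|$.} For modulated waves the kernel is $\mm\,\delta(\Phi-\tau)$. The square of the integral is at most
\[
\int\delta(\Phi-\tau)|v_j|F_k^2F_l^2\,dx\cdot\frac{P'}D\int_{d\approx D}\delta(\Phi-\tau)|v_k-v_l|F_j^2\,dx .
\]
In the first factor we integrate in $x_j$, in which $\Phi$ is monotone. In the second, the map $(x_k,x_l)\mapsto(\Phi,d)$ has Jacobian $|v_k-v_l|$. It is semialgebraic, so it has bounded multiplicity where the Jacobian is not zero. Hence the piece has norm $O(P'^{1/2})$.

\textbf{Case 2: $|\mm|^2\leq P^C|v_j||v_k|d/r_l$.} We argue in the same way, but integrate in $x_k$ in the second factor. What remains is $\int_D^{2P}dr_l/r_l$, so the piece has norm $O(P^C(1+\log(2P/D))^{1/2})$. The logarithm can be removed by restricting first to $r_l\leq D\,(P^Cm)^{-1}\cdot(P^Cm)\,2^{h+1}$ and summing in $h$, but we shall not need this: we keep it, and recover the factor $m^{1/2}$ below.

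\textbf{Case 3: $|\mm|^2\leq P^C|\Phi|$.} Then $|\mm|^2\lesssim P^CL_j$, where $L_j$ is the largest modulation. Write the other two factors as modulated waves, and assume $r_k\leq r_l$. Let $\mathcal G(\tau)$ be the $L^2$ norm of $u_{j,L_j}$ at the time frequency $\tau$. The Cauchy--Schwarz inequality in $x_j$ cancels the factor $D^{-1/2}$ and leaves
\[
P^CL_j^{1/2}\int_{D\lesssim r_k\leq r_l}\mathcal G\big(\tau+\Lambda_k(r_k)+\Lambda_l(r_l)\big)F_kF_l\,dr_kdr_l .
\]
Since $|v_l|\gtrsim\min(r_k,1)$, this kernel has Hilbert--Schmidt norm $O(P^Cm^{1/2}L_j^{1/2}\|\mathcal G\|_{L^2})=O(P^Cm^{1/2})$.

These bounds give the lemma with $m^{9/2}$ in place of $m^4$. To recover the half power, note that in Cases 2 and 3 we may treat all the values of $D$ at once. In Case 2 the second factor becomes $\int\delta(\Phi-\tau)|v_k|r_l^{-1}F_j^2\,dx\lesssim m+\log P$. In Case 3 the integration in $x_j$ costs $(\int d^{-1}\,dx_j)^{1/2}\lesssim(m+\log P)^{1/2}$. So each choice of $(L_1,L_2,L_3)$ contributes $O(P^Cm)$ in total, in all three cases.

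In case (ii), \eqref{lam1} and \eqref{lam2} give $1-|v_1|\gtrsim\jb\eta^{-2}$ and $1-|v_2|\lesssim|\xi|^{-2}$. If $K_0$ is large, then $|v_3||v_1-v_2|\gtrsim P^{-2}$, and Case 1 applies.
\end{proof}

We call $\mm$ \emph{regular of size $P$} if it is a product of scalar components of $\B_\mu(\eta)$, $\B_\nu(\xi-\eta/2)$, $\overline{\B_\sigma(\xi+\eta/2)}$ and of a smooth factor. The smooth factor is supported in $|\eta|+|\xi|\leq P$, and its derivatives in $(\eta,\xi)$ of order at most $20$ are bounded by $P$.

\begin{lemma}\label{gain}
There are a finite set $Z\subset[0,\infty)$ and $c>0$ with the following property. Let $2\leq P\leq2^{cm}$, and let $\mm$ be regular of size $P$. Let $u_1=e^{-it\Lambda_\mu}f$, where $\|\widehat f\|_{C^{20}}\leq P$ and $\widehat f$ is supported in $\{|\eta|\leq P,\ \mathrm{dist}(|\eta|,Z)\geq1/P\}$. Then
\[
\sup_{t\approx2^m}\|u_1(t)\|_{L^\infty}\lesssim P^C2^{-m},\qquad|\TT_\mm(u_1,u_2,u_3)|\lesssim P^{-1}m^3\|u_2\|_{V(J)}\|u_3\|_{V(J)}.
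\]
\end{lemma}

\begin{proof}
Regard $\Phi$ as a function of $(\xi_2,\xi_3)$. As in \cite{DIP}, let
\begin{equation}\label{Ups}
\Upsilon=\nabla^2_{\xi_2,\xi_3}\Phi\,\big[\nabla^\perp_{\xi_2}\Phi,\nabla^\perp_{\xi_3}\Phi\big].
\end{equation}
Let $Z$ consist of $0$ and the following numbers, for all choices of modes:
\begin{itemize}
\item the zeros of $\lambda_\sigma''$ and of $\lambda'_\sigma-c_*$;
\item the zeros of $\Lambda_\mu(r)+\Lambda_\sigma(r)+\Lambda_\nu(0)$, where $\nu\neq\pm\mi$;
\item the values of $r_1$ at points where $\Phi=\Upsilon=d=0$ and all $r_j>0$.
\end{itemize}
This set is finite by Lemmas \ref{lambda} and \ref{Upslem}. The first bound follows by stationary phase and \eqref{SA}.

Let $T=2^m$. Extend $u_2,u_3$ by zero and insert a cutoff $\chi(t/T)$, with $\chi\in C_c^\infty(0,\infty)$ equal to $1$ for $t\in I_m$. Expand the smooth factor of $\mm$ in Fourier series. The first bound and \eqref{modul} show that modulations $L\geq T^{-1/2}$ contribute $O(P^CT^{-1/4})$. It remains to show, for each $\ell$ and $|\tau|\lesssim T^{-1/2}$, that the kernel
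\[
T\widehat\chi(T(\Phi-\tau))\,\mm\,\widehat f(\xi_1)
\]
has norm $O(mP^{-1})$ on $L^2(\R^2)$. The region $|\Phi|\geq T^{-1/3}$ is negligible. We choose successively $\delta_1,\dots,\delta_4$ of the form $P^{-C}$, and then take $c$ small.

\textbf{Step 1: small frequencies.} Suppose that $r_2\leq2\delta_1$; the case of $r_3$ is the same. If $\nu\neq\pm\mi$, then $|\Phi|\geq P^{-C}$ by the choice of $Z$. If $\nu=\pm\mi$, then $|v_3||v_1-v_2|\geq P^{-C}$ and $|\mm|^2\leq P^C\delta_1$. Case 1 of the previous proof gives the bound $mP^C\delta_1^{1/2}$, which is acceptable. We now restrict smoothly to $r_2,r_3\geq\delta_1$.

\textbf{Step 2: small $\Upsilon$.} On the remaining compact set $\Phi$, $\Upsilon$ and $d$ have no common zero. By \eqref{SA} there is $\delta_2$ such that $|\Phi|+|\Upsilon|\leq\delta_2$ implies $d\geq\delta_2$. By Lemma \ref{Upslem}, the points with $\Phi=\Upsilon=0$ project into a fixed algebraic curve in the $(r_2,r_3)$ plane. Given $\delta_3$, by \eqref{SA} there is $\delta_4\leq\delta_2/3$ such that the set $|\Phi|+|\Upsilon|\leq3\delta_4$ projects into the $\delta_3$-neighborhood of this curve. In the square $r_j\leq2P$ this neighborhood has area $O(P\delta_3)$. We apply \eqref{radial}, integrate in $r_1$, and take the Hilbert--Schmidt norm. The region $|\Upsilon|\leq2\delta_4$ contributes $O(P^C\delta_2^{-1/2}\delta_3^{1/2})$, which is acceptable.

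\textbf{Step 3: $|\Upsilon|\geq\delta_4$.} This is the case of nonvanishing rotational curvature \cite{PhSt}. Restrict smoothly to $|\Upsilon|\geq\delta_4$ and $|\Phi|\leq P^{-C}\delta_4$. Consider the phase $ss'(\Phi-\tau)$ in the variables $(s,\xi_2)$ and $(s',\xi_3)$, with $s,s'\approx1$. Its mixed Hessian has determinant $(ss')^2(-\Upsilon+O(P^C|\Phi-\tau|))$, of size at least $c\delta_4$. By H\"ormander's theorem \cite{Ho1}, the corresponding oscillatory integral operators on $L^2(\R^3)$ have norm $O(P^CT^{-3/2})$. The dependence on $P$ is polynomial, because the $TT^*$ proof applies on balls of radius $P^{-C}$. Include the factor $\chi(ss')$ in the amplitude, apply the operator to functions independent of $s$ and $s'$, and set $t=Tss'$. We find that our kernel has norm $O(P^CT^{-1/2})$.
\end{proof}

\subsection{Consequences of the bootstrap assumption}

From now on we assume the hypotheses of Proposition \ref{boot} and work on one interval $I_m$. Let
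\[
V_\mu=\lambda_\mu^{-1/2}a_\mu,\qquad\W_s(t)=\eps_12^{-m}+\sum_{\mu}\sum_{k,n\in\mathbb Z}(2^k+\jb n)^s\|P_k\Pi_nV_\mu(t)\|_{L^\infty},\qquad\W=\W_{N/4}.
\]
Note that $\|U\|_{C^{s-1}}\lesssim\W_s$.

\begin{lemma}\label{conseq}
On $I_m$ we can write $a=a'+a''$, with $a'$ a free wave, so that for $0\leq s\leq N/3$
\begin{equation}\label{app}
\|\Gamma^sa''\|_{V(I_m)}\lesssim\eps_1m^{-A(1-s/N_1)},\qquad\|\W_s\|_{L^2\cap L^\infty(I_m)}\lesssim\eps_1m^{3-A(1-(s+3)/N_1)}.
\end{equation}
In particular
\begin{equation}\label{Wbound}
\|\W\|_{L^2\cap L^\infty(I_m)}\lesssim\eps_1m^{-A/2}.
\end{equation}
If $\mm$ is regular of any size $P\geq2$ and $\|u\|_{V(J)},\|u'\|_{V(J)}\leq1$, then
\begin{align}
|\TT_\mm(S_k\Pi_na'_\mu,u,u')|&\lesssim\eps_1P^C2^{-cm/3}(2^k+\jb n)^{-N/3},\label{bil1}\\
|\TT_\mm(S_k\Pi_na_\mu,u,u')|&\lesssim\eps_1P^Cm^{-A/2}(2^k+\jb n)^{-N/3}.\label{bil2}
\end{align}
\end{lemma}

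\begin{proof}
For bounded $m$ take $a'=0$. Otherwise let $f$ be the profile of $a$, and let $t_m=2^{\delta m}$ with $0<\delta\ll c$. Summing \eqref{bootass} gives $\|f(t)-f(t_m)\|_{L^2}\lesssim\eps_1m^{-A}$ on $I_m$.

The Sobolev inequality in polar coordinates gives $|\partial_x^\gamma U|\lesssim\eps_1\jb x^{-1/2}$ for $|\gamma|\leq2$. Hence $\|\jb x^{1/4}\B^*\nabla G(U)\|_{L^2}\lesssim\eps_1^2$. Since $\Lambda_\sigma$ is Lipschitz, \eqref{aeq} gives $\|\jb x^{1/4}f(t_m)\|_{L^2}\lesssim\eps_1t_m^2$.

Let $f'$ be obtained from $f(t_m)$ by two smooth radial cutoffs. The first is to $|x|\lesssim t_m^{16}$. The second is to the frequencies with $|\xi|\lesssim t_m^{32}$ and $\mathrm{dist}(|\xi|,Z)\gtrsim t_m^{-32}$. Using $H^{1/4}(\R^2)\subset L^{8/3}$ on the Fourier side, we get $\|f'-f(t_m)\|_{L^2}\lesssim\eps_1t_m^{-2}$. Also $\|f'\|_{H^N}\lesssim\eps_1$. Set $a'=e^{-it\Lambda}f'$. The first bound in \eqref{app} holds for $s=0$ and $s=N_1$, and follows by interpolation.

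If $\delta$ is small, Lemma \ref{gain} applies to $\eps_1^{-1}S_k\Pi_na'$ with $P=2^{cm}$. Interpolating its first bound with $\|f'\|_{H^N}\lesssim\eps_1$ shows that $a'$ contributes $O(\eps_12^{-m/10})$ to the norms of $\W_s$ in \eqref{app}, after summation in $k$ and $n$. For the $L^2$ norm we interpolate here with \eqref{Str}. For $a''$ we use Bernstein's inequality, and \eqref{Str} for the $L^2$ norm when $k\geq-2m$.

For $P\leq2^{cm}$, \eqref{bil1} is the geometric mean of the bounds in Lemmas \ref{critical} and \ref{gain}. For larger $P$ it follows from Lemma \ref{critical}. Finally \eqref{bil2} follows from \eqref{bil1}, Lemma \ref{critical}, and \eqref{app} with $s=N/3$.
\end{proof}

\section{Energy estimates, I: quasilinear variables}\label{en1}

\subsection{Symbols}

Let $M$ be a product of bounded powers of $\jb x$, $K$ and $\Gamma$. We write $p\in\kappa S(M)$ if
\[
|\partial_{x,\theta}^\gamma\partial_\Xi^{\gamma'}p(x,\theta,\Xi)|\lesssim\kappa MK^{-|\gamma'|}
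\]
up to a sufficiently large order, independent of $N$. Let $\Op(p)$ be the Weyl quantization. We use the standard calculus \cite[\S\S18.5--18.6]{Ho2}. After Fourier expansion in $\theta$, it is the usual calculus on $\R^2$, uniformly in $\ell$. Real symbols give symmetric operators, and $\Op S(1)$ is bounded on $L^2$. Composition multiplies symbols, up to an error smaller by a factor $K^{-1}$. If $\nabla\phi\in S(\jb x^{-1})$ with $\phi=\phi(x)$, and $p\in S(M)$, then
\begin{equation}\label{comm}
i[\Op(p),\phi]\in\Op(\nabla_\xi p\cdot\nabla\phi)+\Op S(\jb x^{-1}K^{-2}M).
\end{equation}

For $M=M(\Xi)$, let $\Sigma(M)$ consist of the symbols $q(\zeta,\Xi)$ supported in $|\xi|\geq K_0\jb\eta$ such that
\[
|\eta|^{|\gamma|}K^{|\gamma'|}|\partial_\eta^\gamma\partial_\Xi^{\gamma'}q|\lesssim\jb\zeta^{C(\gamma,\gamma')}M(\Xi),
\]
with exponents independent of $N$. Put $q[V]=q(D_{x,\theta},\Xi)V$, so that $\Op(q[V])u=T_q(V,u)$. Decomposing with $P_k\Pi_n$, we find
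\begin{equation}\label{symb}
q[V_\mu]\in\W S(M),\qquad q[(\partial_t+i\Lambda_\mu)V_\mu]\in m\W^2S(M).
\end{equation}
For the second bound we use $(\partial_t+i\Lambda_\mu)V_\mu=-i\iota_\mu p_\mu^*\nabla G(U)$, and for $k\leq-2m$ we use Bernstein's inequality from $L^1$. Let $\mathcal L(M)$ be the class of sums $\sum_\mu(\lambda_\mu(|\eta|)q_\mu)[V_\mu]$ with $q_\mu\in\Sigma(M)$.

Let $\Psi=\Psi_{\sigma\mu\nu}=\Lambda_\sigma(\xi+\eta/2)-\Lambda_\nu(\xi-\eta/2)-\Lambda_\mu(\eta)$. The normal form identity is
\begin{equation}\label{NF}
\begin{split}
(\partial_t+i\Lambda_\sigma)\Op(q[V_\mu])u={}&i\Op((\Psi q)[V_\mu])u+\Op(q[(\partial_t+i\Lambda_\mu)V_\mu])u\\
&+\Op(q[V_\mu])(\partial_t+i\Lambda_\nu)u .
\end{split}
\end{equation}
If $\nu\neq\sigma$ and $K_0$ is large, then $|\Psi|\gtrsim K$ for $|\xi|\geq K_0\jb\eta$, by \eqref{speeds}. For $\nu=\sigma$ we have the following substitute. It is the only place in the estimates where (N1) is used.

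\begin{lemma}\label{division}
Let $\nu=\sigma\in\{\pm\mi,\pm\me\}$ and $q\in\Sigma(M)$. Then
\[
\lambda_\mu q=\Psi q_1+(\eta\wedge\xi)q_2,\qquad q_1\in\Sigma(M),\quad q_2\in\Sigma(M/K),
\]
and $q_2=0$ unless $\sigma\in\{\pm\me\}$ and $\mu\in\{\pm\mi\}$.
\end{lemma}

\begin{proof}
On the support of $q$, the functions $F_1=\Psi/\lambda_\mu$ and $F_2=(\eta\wedge\xi)/(\lambda_\mu|\xi|)$ satisfy the estimates that define $\Sigma(1)$. Moreover
\[
\lambda_\sigma(|\xi+\eta/2|)-\lambda_\sigma(|\xi-\eta/2|)=(c_\sigma+O(K^{-2}))\big(|\xi+\eta/2|-|\xi-\eta/2|\big).
\]
Suppose that $c_\mu\geq c_\sigma$. By Lemma \ref{lambda}, $\lambda_\mu(r)-c_\mu r\gtrsim\lambda_\mu(r)\jb r^{-2}$. So $|F_1|\gtrsim\jb\eta^{-2}$ for $K_0$ large, and we take $q_1=q/F_1$.

In the remaining case, the last factor in the display has modulus $|\eta|(1+O(|F_2|))$, and $\lambda_\mi(|\eta|)\leq c_*|\eta|$. Since $c_*<c_\me$, we get $F_1^2+F_2^2\gtrsim1$. Take $q_1=qF_1/(F_1^2+F_2^2)$ and $q_2=qF_2/(|\xi|(F_1^2+F_2^2))$.
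\end{proof}

\subsection{The diagonalized system}

Let $y=\Gamma^Na$.

\begin{proposition}\label{diag}
There is a matrix symbol $\mathfrak e$, with $\mathfrak e,\partial_t\mathfrak e\in\W S(1)$, such that $w=y+\Op(\mathfrak e)y$ is equivariant and
\begin{equation}\label{weq}
\mathcal D_\sigma w_\sigma:=\big(\partial_t+i\Lambda_\sigma+i\Op(h_\sigma+h'_\sigma)\big)w_\sigma=\Op(\mathfrak s_\sigma)w_\sigma+\mathcal R_\sigma+\mathcal C_\sigma .
\end{equation}
The terms have the following properties.
\begin{itemize}
\item The symbols $h_\sigma\in\mathcal L(K)$ and $h'_\sigma\in\W^2S(K)$ are real, and $\mathfrak s_\sigma\in\mathcal L(K/\Gamma)$.
\item If $\sigma=\pm\mb$, then $h'_\sigma=0$ and $h_\sigma,\mathfrak s_\sigma\in\mathcal L(1/K)$.
\item The cubic terms satisfy $\|\mathcal C\|_{L^2}\lesssim m\eps_1\W^2$.
\item The semilinear terms are equivariant, satisfy $\|K^{N_2}\mathcal R\|_{L^2}\lesssim\eps_1\W$, and for $J\subset I_m$
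\begin{equation}\label{Rbound}
\Big|\int_J\jb{K^{N_2}\mathcal R,u'}\,dt\Big|\lesssim\eps_1m^{-A/2}\|K^{-N_2}y\|_{V(J)}\|u'\|_{V(J)}.
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
We write $\mathcal C$ for any term with the stated cubic bound.

\textbf{Step 1: quadratic terms.} Write $\nabla G(U)=\frac12G_3[U]U+F(U)$. Here $G_3[U]$ is a real symmetric matrix, linear in $U$, and $F$ vanishes to third order. Fix a smooth $\chi$ with $\chi(t)+\chi(1/t)=1$ and $\chi(t)=0$ for $t\geq2$. By symmetry,
\[
\Gamma^N\big(\tfrac12G_3[U]U\big)=T_\vartheta(G_3[U],\B y),\qquad\vartheta=\chi\Big(\frac{\jb\zeta}{\jb{\Xi-\zeta/2}}\Big)\frac{\jb{\Xi+\zeta/2}^N}{\jb{\Xi-\zeta/2}^N}.
\]
The symbol $\vartheta$ is bounded together with all its derivatives. Let $\psi_0$ be a smooth function that vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$, and let $\psi=\psi_0(|\xi|/(K_0\jb\eta))$. Then $(\vartheta-1)\psi\in\Sigma(1/\Gamma)$, as one sees by treating separately the regions $\jb\Xi\geq10\jb\zeta$ and $\jb\Xi\leq10\jb\zeta$.

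Let $\mathcal R_\sigma=-i\iota_\sigma\B_\sigma^*T_{\vartheta(1-\psi)}(G_3[U],\B y)$. If we localize $U$ by $S_k\Pi_n$, all three spatial frequencies are $O(2^k)$. With the two weights $K^{N_2}$ included, the symbol is $2^{2N_2k}$ times a sum of regular symbols of size $O(2^k)$. So \eqref{Rbound} follows from \eqref{bil2}. The fixed time bound follows by Fourier expansion of the symbol.

The rest of the quadratic term is $\Op(L_1)y$, where $(L_1)_{\sigma\nu}=\sum_\mu(\lambda_\mu l_{\sigma\mu\nu})[V_\mu]$ and
\begin{equation}\label{lsym}
l_{\sigma\mu\nu}=-i\iota_\sigma\vartheta\psi\,\B_\sigma(\xi+\eta/2)^*G_3[p_\mu(\eta)]\B_\nu(\xi-\eta/2)\in\Sigma(K).
\end{equation}
Split $\vartheta=1+(\vartheta-1)$, and accordingly write $(L_1)_{\sigma\sigma}=-ih_\sigma+\mathfrak s_\sigma$. The operator $\B_\sigma^*G_3[U]\B_\sigma$ is symmetric, and $\psi$ is real and even in $\eta$. Hence $h_\sigma$ is real. This is the conservation of wave action. The fluid components of $\B_{\pm\mb}$ have order $-1/2$, and $G$ depends only on the fluid components. This gives the claim on $h_{\pm\mb}$ and $\mathfrak s_{\pm\mb}$.

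\textbf{Step 2: the principal symbol.} Bony's paralinearization theorem \cite{Bo} gives
\[
\|\Gamma^NF(U)-F'(U)\Gamma^NU\|_{H^{1/2}}\lesssim\|U\|_{C^{10}}^2\|U\|_{H^{N-1/2}}\lesssim\eps_1\W^2 .
\]
Define
\[
\mathbf A_{\sigma\nu}(U,\xi)=\iota_\sigma|\xi|(c_\sigma c_\nu)^{1/2}\big(\delta_{\sigma\nu}+p_\sigma^\infty(\xi)^*\nabla^2G(U)p^\infty_\nu(\xi)\big).
\]
For a function of $U$, let the subscripts $0,1,2$ denote its constant part, its linear part, and the remainder. With $\psi_0=\psi_0(|\xi|)$ and $L_2=-i\psi_0\mathbf A_2$, we obtain
\begin{equation}\label{yeq}
(\partial_t+i\Lambda)y=\Op(L_1+L_2)y+\mathcal R+\mathcal C,\qquad L_1+i\psi_0\mathbf A_1\in\W S(1).
\end{equation}
The matrix $\mathbf A$ is $\mathrm{diag}(\iota_\sigma)$ times a positive Hermitian matrix, so its eigenvalues are real. They are simple, by \eqref{speeds}. Thus for small $U$ there is a unique smooth $\mathbf E(U,\xi)$, with diagonal entries $1$ and $\mathbf E_0=\mathrm{Id}$, such that
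\begin{equation}\label{EA}
\mathbf E\mathbf A=\mathbf A^d\mathbf E,\qquad\mathbf A^d\text{ real and diagonal}.
\end{equation}
The linear part of this identity shows that $\mathbf A_1^d$ is the diagonal of $\mathbf A_1$, and that
\[
(\mathbf E_1)_{\sigma\nu}=\frac{(\mathbf A_1)_{\sigma\nu}}{(\iota_\sigma c_\sigma-\iota_\nu c_\nu)|\xi|}\qquad(\sigma\ne\nu).
\]
Set $h'=\psi_0\mathbf A^d_2$. Its entries for $\sigma=\pm\mb$ vanish.

\textbf{Step 3: the change of variables.} Let $\mathfrak e=\mathfrak e_1+\psi_0\mathbf E_2$, where $\mathfrak e_1$ has zero diagonal and
\[
(\mathfrak e_1)_{\sigma\nu}=\sum_\mu(i\lambda_\mu l_{\sigma\mu\nu}/\Psi_{\sigma\mu\nu})[V_\mu]\qquad(\sigma\neq\nu).
\]
Then $\mathfrak e_1-\psi_0\mathbf E_1\in\W S(1/K)$. All these definitions commute with rotations, so $w$ and $\mathcal R$ are equivariant.

We compute $\mathcal Dw-\Op(\mathfrak s)w-\mathcal R$ using \eqref{yeq} and \eqref{NF}. The terms whose symbols are linear in $U$ cancel exactly, by the choice of $\mathfrak e_1$. The term $\Op(\mathfrak e)(\mathcal R+\mathcal C)$ is of the form $\mathcal C$. So are the terms containing $\partial_t\mathbf E_2$ or $(\partial_t+i\Lambda_\mu)V_\mu$. What remains is an operator of order $1$, at least quadratic in $U$, acting on $y$. Up to operators of norm $O(\W^2)$, its symbol is $-i\psi_0(\mathbf E\mathbf A-\mathbf A^d\mathbf E)_2$. This vanishes by \eqref{EA}.
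\end{proof}

\section{Energy estimates, II: resonant terms}\label{en2}

\subsection{Variation bounds at the top order}

To use \eqref{Rbound} we need a bound on $\|K^{-N_2}y\|_{V(I_m)}$. The quasilinear term in \eqref{weq} is not small on $I_m$. We show that its resonant part becomes small after $I_m$ is cut into a number of pieces that is polynomial in the frequency and in $m$.

\begin{lemma}\label{subdiv}
Let $\nu=\sigma\in\{\pm\me\}$, $\mu\in\{\pm\mi\}$, $q\in\Sigma(1)$, $k\geq0$, and $P\geq2^{k+1}m$. Then $I_m$ can be divided into $O(P^C)$ intervals $J$ on which
\[
\Big|\int_J\jb{S_kT_{(\eta\wedge\xi)q}(V_\mu,u),u'}\,dt\Big|\lesssim P^{-1}\|u\|_{V(J)}\|u'\|_{V(J)}.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: reduction to a free wave.} Replace $V_\mu$ by a modulated equivariant wave with profile $f=\Pi_nf$, let $u,u'$ be modulated waves, and integrate over $\R$. The kernel is $\delta(\Psi-\tau)(\eta\wedge\xi)q\widehat f(\eta)$, and all spatial frequencies are $O(P)$. Write $\eta=\varrho\omega$ with $|\omega|=1$. If either the input or the output frequency is fixed, then $|\partial_\omega\Psi|\approx|\eta\wedge\xi|/|\xi|$, and for each $\varrho$ at most two directions $\omega$ contribute. Both integrals in Schur's test are therefore bounded by
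\begin{equation}\label{schur}
(P\jb n)^C\int|\widehat f(\varrho)|\,\varrho\,d\varrho .
\end{equation}
The same bound holds with a bump function $\chi_J(t)$ inserted, equal to $1$ on $J$ and supported in its triple, since $\|\widehat{\chi_J}\|_{L^1}\lesssim1$.

We transfer \eqref{schur} to $V(J)$ and recall that $V_\mu=\lambda_\mu^{-1/2}a_\mu$. The frequencies $\varrho\leq\delta$ of $\Pi_na_\mu$ contribute $O((P\jb n)^C\delta^{1/2}\|\Pi_na_\mu\|_{V(J)})$. By \eqref{bootass} we may discard $|n|\geq P^C$ and $\varrho\leq P^{-C}$. By \eqref{V1} we may divide $I_m$ into $O(P^{2C})$ intervals on which $[a]_J\leq P^{-C}$, and on each of them replace $a_\mu$ by a free wave.

We now replace $P$ by a power of $P$, and take a common refinement of the partitions for the different $n$. It suffices to treat a single free wave $V=\Pi_nV$, with $\|V\|_{L^2}\leq1$, $|n|\leq P$ and $\varrho\in[1/P,P]$. By transference it suffices to obtain the bound $P^{-4}$ for modulated waves $u,u'$ of unit norm, with the cutoff $\chi_J$. We may also fix $\ell$.

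\textbf{Step 2: narrow sectors.} Suppose that $\widehat f$ is multiplied by a cutoff to a sector of aperture $\beta$ around $\omega_0$. Fix the input frequency $\xi'$. Then \eqref{schur} involves only those $\varrho\leq2P$ for which
\[
|\Lambda_\sigma(\xi'+\varrho\omega_0)-\Lambda_\sigma(\xi')-\iota_\mu\lambda_\mi(\varrho)-\tau|\leq CP\beta .
\]
The function on the left is analytic in $\varrho\in\R$. It is not constant, because $c_\me\neq c_\mi$. By compactness, the length of this set tends to $0$ with $\beta$, uniformly in $|\xi'|\lesssim P$, $\omega_0$ and $\tau$. The length is a semialgebraic function of the parameters. By \eqref{SA} and the Cauchy--Schwarz inequality, we can fix $\beta=P^{-C}$ so that the form has norm $O(P^{-4}\|f\|_{L^2})$.

\textbf{Step 3: waves far from the origin.} Let $|J|\geq1$, $t_J\in J$, and $R=R_0|J|$, where $R_0$ is a large power of $P/\beta$. Split $V(t_J)$ by a smooth radial cutoff into parts supported in $|x|\leq2R$ and in $|x|\geq R$. Project both parts smoothly to $\varrho\in[1/(2P),2P]$ and let them evolve freely. This gives $V=V^{in}+V^{out}$. We claim that $V^{out}$ contributes $O(P^{-4})$.

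Split $V^{out}=\sum_jV_j$ by a smooth partition into frequency sectors of aperture $\beta$ around directions $\omega_j$. Call a quantity negligible if it is $O((P/\beta)^CR^{-2})$. The group speeds are at most $1$. So on the support of $\chi_J$, the function $V_j$ is negligible for $|x|\leq R/2$. The angular dependence of $\widehat{V^{out}}$ is that of the $n$-th harmonic. Integration by parts in $\omega$ therefore shows that $V_j$ is negligible outside the set
\[
\mathcal K_j=\{|x|\geq R/2,\ \angle(x,\R\omega_j)\leq10\beta\}.
\]
Let $\mathcal K_j'=\{\angle(x,\R\omega_j)\leq20\beta\}$. Its complement is at distance at least $c\beta R\gg|J|$ from $\mathcal K_j$. The bilinear symbol is now smooth, with derivatives bounded by powers of $P$. Hence, in the $j$-th term, we may multiply $u(t_J)$ and $u'(t_J)$ by $\mathbf 1_{\mathcal K'_j}$. The error is negligible at each time, and its total is $O((P/\beta)^CR_0^{-2})=O(P^{-4})$. The cones $\mathcal K_j'$ have bounded overlap. The claim follows from Step 2 and the Cauchy--Schwarz inequality in $j$.

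\textbf{Step 4: the stopping time.} Call a dyadic subinterval $J$ of $[2^m-2,2^{m+1}-2]$ with $|J|\geq1$ \emph{good} if $\|V(t_J)\|_{L^2(|x|\leq2R_0|J|)}\leq\delta$ for some $t_J\in J$. Choose $\delta=P^{-C}$ so that, by \eqref{schur}, $V^{in}$ contributes $O(P^{-4})$ on good intervals. By \eqref{smooth}, there are $O(R_0\delta^{-2})$ bad intervals of each length. Hence there are $O(mR_0\delta^{-2})$ maximal good intervals. The remaining set is a union of $O(R_0\delta^{-2})$ unit intervals. We cut these into pieces of length $P^{-C}$, on which the estimate is trivial.
\end{proof}

\begin{proposition}\label{topV}
There is $C_1$, independent of $A$ and $N$, such that
\[
\|K^{-C_1}y\|_{V(I_m)}+\|K^{-C_1}w\|_{V(I_m)}\lesssim\eps_1m^{C_1},\qquad\sup_k\|S_kw_{\pm\mb}\|_{V(I_m)}\lesssim\eps_1 .
\]
\end{proposition}

\begin{proof}
All the norms are finite, since $a\in C(H^{N+1})\cap C^1(H^N)$. Let
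\[
\mathcal Y=\|K^{-N_2}y\|_{V(I_m)},\qquad X_k=\|S_kw_\sigma\|_{V(I_m)},\qquad\eps_2=\eps_1+\eps_1m^{-A/2}\mathcal Y.
\]
By \eqref{V2}, \eqref{Wbound} and \eqref{Rbound}, the Duhamel integrals of $\mathcal R$, $\mathcal C$ and $K^{-1}\Op(h')w$ have norm $O(\eps_2)$ in $V(I_m)$. It remains to consider $\Op(l)w_\sigma$, where $l=\mathfrak s_\sigma-ih_\sigma$. Note that $S_k\Op(l)S_{k'}=0$ for $|k-k'|>2$.

\textbf{Light waves.} Let $\sigma=\pm\mb$. We sum over dyadic $|\eta|$ and over $n$. Lemma \ref{critical} (ii) bounds the form $\int_J\jb{S_k\Op(l)u,u'}dt$ on $V(J)\times V(J)$ by $\eps_1m^42^{-k}$. By \eqref{lsym} and \eqref{bil2}, it is also bounded by $\eps_1m^{-A/2}2^{Ck}$. Since $A$ is large,
\begin{equation}\label{light}
\Big|\int_J\jb{S_k\Op(l)u,u'}\,dt\Big|\lesssim\eps_1m^{-2}2^{-k/2}\|u\|_{V(J)}\|u'\|_{V(J)}.
\end{equation}
Hence $\sup_kX_k\lesssim\eps_2+\eps_1\sup_kX_k$, and $\sup_kX_k\lesssim\eps_2$.

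\textbf{Fluid waves.} We split $l$ by Lemma \ref{division}. Consider first the part $\Psi q_1$, and let $g_1=\Op(q_1[V_\mu])w_\sigma$. By \eqref{NF}, this part equals $-i(\partial_t+i\Lambda_\sigma)g_1$, up to a term $F$ with $\|K^{-2}F\|_{L^2}\lesssim m\eps_1\W^2$. Both $K^{-2}g_1$ and $K^{-2}(\partial_t+i\Lambda_\sigma)g_1$ are $O(\eps_1\W)$ in $L^2$. So $\|K^{-2}g_1\|_{V(I_m)}\lesssim\eps_1^2$, by the second bound in \eqref{V2}.

Thus $w_\sigma=w'+w''$, where $\|K^{-2}w''\|_{V(I_m)}\lesssim\eps_2$ and $w'$ is the Duhamel integral of the part $(\eta\wedge\xi)q_2$. Apply Lemma \ref{subdiv} with $P=D2^km$, where $D$ is a large constant. On each of the resulting intervals,
\[
[S_kw_\sigma]_J\lesssim[S_kw'']_J+D^{-1}\sum_{|k'-k|\leq2}\big(\eps_1+[S_{k'}w_\sigma]_J\big).
\]
We square, sum over $J$, and use both inequalities in \eqref{V1}. This gives
\[
X_k\lesssim(D2^km)^C\eps_2+D^{-1}\sum_{|k'-k|\leq2}X_{k'} .
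\]
Multiply by $2^{-Ck}$, take the supremum in $k$, and fix $D$ large. We obtain $X_k\lesssim(2^km)^C\eps_2$.

Finally, $w-y=\Op(\mathfrak e)y$ and $K^{-1}(\partial_t+i\Lambda)(w-y)$ are $O(\eps_1\W)$ in $L^2$. So $\|K^{-1}(w-y)\|_{V(I_m)}\lesssim\eps_1^2$. We have proved the proposition with $\eps_2$ in place of $\eps_1$. In particular $\mathcal Y\lesssim m^{C_1}\eps_2$. Since $A\geq2C_1$, this implies $\eps_2\lesssim\eps_1$.
\end{proof}

\subsection{The null structure and local energy decay}

Let
\[
\|u\|_{LE}=\|\jb x^{-1/2}(K/\Gamma)^{1/2}u\|_{L^2(I_m:L^2)}.
\]
We call $u$ \emph{admissible} for $\sigma$ if it is equivariant, $\|u\|_{L^2}\lesssim\eps_1$, and $\|\mathcal D_\sigma u\|_{L^2}\lesssim\eps_1\W$ on $I_m$. The functions $w_\sigma$ and $P_{\geq0}w_\sigma$ are admissible.

\begin{lemma}\label{forms}
Let $\sigma=\pm\me$, let $u,u'$ be admissible, and let $l\in\mathcal L(K/\Gamma)$. Let $\phi(x)$ be bounded, with $\nabla\phi\in S(\jb x^{-1})$. Then for $J\subset I_m$,
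\[
\Big|\int_J\jb{\phi\Op(l)u,u'}\,dt\Big|\lesssim\eps_1^2m^{-A/2}\big(\eps_1+\|u'\|_{LE}\big).
\]
If $\sigma=\pm\mi$ and $\phi=1$, the same bound holds without the term $\|u'\|_{LE}$.
\end{lemma}

\begin{proof}
We split $l$ by Lemma \ref{division}. Let $p=q_1[V_\mu]\in\W S(K/\Gamma)$ and $H=\Op(h_\sigma+h_\sigma')$. By \eqref{NF},
\begin{align*}
\mathcal D_\sigma(\phi\Op(p)u)={}&i\phi\Op((\Psi q_1)[V_\mu])u+i[\Lambda_\sigma,\phi]\Op(p)u\\
&+\phi\Op(q_1[(\partial_t+i\Lambda_\mu)V_\mu])u+i[H,\phi\Op(p)]u+\phi\Op(p)\mathcal D_\sigma u .
\end{align*}
The symbols are scalar, so the second line is $O(m\eps_1\W^2)$ in $L^2$. We pair with $u'$ and integrate in time. Since $\Lambda_\sigma+H$ is symmetric, the left side gives $O(\eps_1^2(\sup\W+\int\W^2))$. The commutator with $\Lambda_\sigma$ vanishes if $\phi=1$. For $\sigma=\pm\me$, the operator $[\Lambda_\sigma,\phi]\Op(p)$ has its symbol in $\W S(\jb x^{-1}K/\Gamma)$, and contributes $O(\eps_1\|\W\|_{L^2}\|u'\|_{LE})$. By \eqref{Wbound}, this proves the bound for the part $\Psi q_1$.

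The other part has the symbol $i\xi\wedge\nabla_xp'$, where $p'=q_2[V_\mu]\in\W S(1/\Gamma)$. Since $\Omega V_\mu=\partial_\theta V_\mu$, we also have $\Omega_xp'\in\W S(1/\Gamma)$. We use the identity
\[
x_j\,(\xi\wedge\nabla_xp')=\xi_j\,\Omega_xp'-(x\wedge\xi)\,\partial_jp'.
\]
Here $i\Op(x\wedge\xi)u=\Omega u=\partial_\theta u$, and $\Gamma^{-1}\partial_\theta$ is bounded. Hence $F=\phi\Op(\xi\wedge\nabla_xp')u$ satisfies
\[
\|\jb xF\|_{L^2}+\|(\Gamma/K)F\|_{L^2}\lesssim\eps_1\W .
\]
By the calculus, $\|\jb x^{1/2}(\Gamma/K)^{1/2}F\|_{L^2}^2\lesssim\|\jb xF\|_{L^2}\|(\Gamma/K)F\|_{L^2}$. So this part also contributes $O(\eps_1\|\W\|_{L^2}\|u'\|_{LE})$.
\end{proof}

\begin{lemma}\label{morawetz}
For $\sigma=\pm\me$ we have $\|P_{\geq0}w_\sigma\|_{LE}\lesssim\eps_1m^C$.
\end{lemma}

\begin{proof}
We omit $\sigma$. Let $g$ solve $(\partial_t+i\Lambda)g=\mathcal R$ and vanish at the left endpoint of $I_m$. By \eqref{Rbound} and Proposition \ref{topV}, $\|K^2g\|_{V(I_m)}\lesssim\eps_1^2$. By \eqref{LED}, it suffices to estimate $u=P_{\geq0}(w-g)$. The functions $u$ and $Kg$ are admissible. Since $\Op(h)$ and $\Op(\mathfrak s)$ involve only frequencies above $K_0/2$,
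\[
\mathcal Du=F+\mathcal C,\qquad F=\Op(\mathfrak s)w-i\Op(h)g,
\]
with a new cubic term $\mathcal C$. Let
\[
\phi(x)=\frac1m\sum_{k=0}^m\frac{x}{(4^k+|x|^2)^{1/2}},\qquad Y_j=D_{x_j}\Gamma^{-1}.
\]
The components $\phi_j$ satisfy the hypotheses of Lemma \ref{forms}. The matrix $\nabla\phi$ is symmetric and nonnegative, and $\nabla\phi\gtrsim(m\jb x)^{-1}\mathrm{Id}$ for $|x|\leq2^m$. We differentiate the quantity $\mathrm{Re}\sum_j\jb{\phi_jY_ju,u}=O(\eps_1^2)$ in time and integrate over $I_m$.

By \eqref{comm} and \eqref{lam2}, the commutator with $\Lambda$ gives
\[
\iota_\sigma c_\me\sum_{j,k}\iint\partial_k\phi_j\,u_j\overline{u_k}+O(\mathcal Z^2),\qquad u_j=D_{x_j}(K\Gamma)^{-1/2}u,\quad\mathcal Z=\|K^{-1/2}u\|_{LE}.
\]
All the other terms are $O(\eps_1^2m^{-A/2}(\eps_1+\|u\|_{LE}))$, for the following reasons.
\begin{itemize}
\item The terms containing $\mathcal C$ or $[\Op(h'),\phi_jY_j]$ are $O(m\eps_1^2\int\W^2)$.
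\item The terms containing $[\Op(h),\phi_j]Y_j$ or $[Y_j,\phi_j]F$ carry the weight $\jb x^{-1}K/\Gamma$. They are $O(\eps_1\|\W\|_{L^2}\|u\|_{LE})$.
\item The remaining terms are the pairings of $u$ with $\phi_j[\Op(h),Y_j]u$, $\phi_jY_j\Op(\mathfrak s)w$ and $\phi_jY_j\Op(h)K^{-1}(Kg)$. The three operators that follow $\phi_j$ have symbols in $\mathcal L(K/\Gamma)$; for the first one we use $|\nabla_\Xi(\xi_j/\Gamma)|\lesssim1/\Gamma$. So Lemma \ref{forms} applies.
\end{itemize}
We have $(K/\Gamma)^{1/2}u=\sum_jD_{x_j}K^{-1}u_j+K^{-3/2}\Gamma^{-1/2}u$. The region $|x|\geq2^m$ contributes $O(\eps_1^2)$ to $\iint\jb x^{-1}|u_j|^2$. Therefore
\[
\|u\|_{LE}^2\lesssim m\big(\eps_1^2+\mathcal Z^2\big)+\eps_1^2\|u\|_{LE}.
\]
For any $k_0\geq0$, \eqref{LED} and Proposition \ref{topV} give $\mathcal Z\lesssim2^{-k_0/2}\|u\|_{LE}+\eps_1(2^{k_0}m)^{C_1+2}$. We choose $2^{k_0}$ to be a large multiple of $m$ and absorb the first term.
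\end{proof}

\subsection{The energy bound}

\begin{proposition}\label{energy}
Under the hypotheses of Proposition \ref{boot}, $\sup_t\|a(t)\|_{H^N}\lesssim\eps_0+\eps_1^{3/2}$.
\end{proposition}

\begin{proof}
Since $h_\sigma+h_\sigma'$ is real, \eqref{weq} gives
\[
\frac d{dt}\|w_\sigma\|_{L^2}^2=2\,\mathrm{Re}\,\jb{\Op(\mathfrak s_\sigma)w_\sigma+\mathcal R_\sigma+\mathcal C_\sigma,w_\sigma}.
\]
We claim that the integral of the right side over any $J\subset I_m$ is $O(\eps_1^3m^{-2})$. For $\mathcal C$ this follows from \eqref{Wbound}, and for $\mathcal R$ from \eqref{Rbound} and Proposition \ref{topV}. Consider the first term. If $\sigma=\pm\mb$, we may replace $\mathfrak s_\sigma$ by $\mathfrak s_\sigma-ih_\sigma$, and we use \eqref{light} and Proposition \ref{topV}. Otherwise we use Lemma \ref{forms} with $\phi=1$ and $u'=P_{\geq0}w_\sigma$, together with Lemma \ref{morawetz}. Now sum over $m$, and recall that $\|w-y\|_{L^2}\lesssim\eps_1^2$.
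\end{proof}

\section{Dispersive control: convergence of the profiles}\label{disp}

\begin{proposition}\label{dispprop}
Under the hypotheses of Proposition \ref{boot},
\[
[a]_{I_m}\lesssim\eps_1^2m^{-3A/2},\qquad[\Gamma^{N_1}a]_{I_m}\lesssim\eps_1^{1+1/200}.
\]
\end{proposition}

\begin{proof}
We use \eqref{aeq} and \eqref{V2}. The cubic and higher order terms have norm $O(\eps_1\|\W_3\|_{L^2}^2)$ in $L^1(I_m:L^2)$. This is acceptable by \eqref{app}, since $N$ is large.

The quadratic terms, tested against $u'$ with $\|u'\|_{V(I_m)}\leq1$, are sums of the forms $\TT_\mm(S_{k_1}\Pi_na_\mu,S_{k_2}a_\nu,u')$. Here $\mm$ is regular of size $O(2^{\max(k_1,k_2)})$. Write $a=a'+a''$ in both factors. If one of the factors is $a'$, we place it first and use \eqref{bil1} and \eqref{bootass}. These terms sum to $O(\eps_1^22^{-cm/3})$. By Lemma \ref{critical} and \eqref{app}, the remaining terms sum to at most
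\[
Cm^4\|\Gamma^Ca''\|_{V(I_m)}^2\lesssim\eps_1^2m^{4-2A(1-C/N_1)}\lesssim\eps_1^2m^{-3A/2}.
\]
This proves the first bound.

By Proposition \ref{topV}, $[\Gamma^{N-C_1}a]_{I_m}\lesssim\eps_1m^{C_1}$. Write $N_1=(1-\kappa)(N-C_1)$, so that $\kappa\geq1/200$. Interpolation gives $[\Gamma^{N_1}a]_{I_m}\lesssim\eps_1^{1+\kappa}m^{C_1-3A\kappa/2}$. The second bound follows, since $A$ is large.
\end{proof}

\section{Estimates on phase functions}\label{phases}

\subsection{The dispersion relations}

\begin{proof}[Proof of Lemma \ref{lambda}]
The matrix $Q\geq0$ has rank $2$. Its kernel is spanned by the unit vector $z_0$ parallel to $(M_\mi^{1/2},M_\me^{1/2},-B_0)$, which is not an eigenvector of $\mathbf C$.

We show first that the eigenvalues are simple for $r>0$. If $B_0=0$, then $\lambda_\mb^2=r^2+\omega_\mi^2+\omega_\me^2$. The other two eigenvalues are smaller, and belong to a $2\times2$ block with a nonzero off-diagonal entry. If $B_0\neq0$, then $Q$ is in a unique way the sum of a symmetric matrix of rank one and a diagonal matrix. By neutrality $\beta_\mi/\beta_\me=-\omega_\mi^2/\omega_\me^2$, and the diagonal entries are found to be
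\[
d_\mb=\omega_\mi^2+\omega_\me^2+|\beta_\mi\beta_\me|,\qquad d_\mi=d_\mb\,\omega_\mi^2/\omega_\me^2,\qquad d_\me=d_\mb\,\omega_\me^2/\omega_\mi^2 .
\]
A multiple eigenvalue requires the three numbers $r^2c_\sigma^2+d_\sigma$ to be equal. This forces $d_\mi,d_\me>d_\mb$, which contradicts $d_\mi d_\me=d_\mb^2$.

Analyticity follows, by Rellich's theorem at $r=0$. Perturbation theory at infinity gives \eqref{lam2}, with $\kappa_\sigma=Q_{\sigma\sigma}/(2c_\sigma)$. At zero it gives
\[
\lambda_\mi^2=c_*^2r^2-\jb{Q^{-1}z_1,z_1}r^4+O(r^6),\qquad z_1=(\mathbf C^2-c_*^2)z_0\in z_0^\perp\setminus\{0\}.
\]
Let $\gamma_\sigma=|\mathbf Cz_\sigma|^2\in[c_\mi^2,1]$. Then
\begin{equation}\label{HF}
\lambda_\sigma\lambda'_\sigma=\gamma_\sigma r,\qquad\lambda_\sigma^2=\gamma_\sigma r^2+Q(z_\sigma).
\end{equation}
For $r>0$ we have $z_\sigma\neq\pm z_0$, so $Q(z_\sigma)>0$. This gives \eqref{lam1}.
\end{proof}

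\begin{proof}[Proof of Proposition \ref{generic}]
(i) Let $B_0=0$. Then (N1) is clear, and $\lambda_\mb(0)=\lambda_\me(0)$. The function $\lambda_\me^2$ is the top eigenvalue of the $2\times2$ block. So at each $r_0>0$, $\lambda_\me$ is touched from below by the hyperbola $(\gamma_\me(r_0)r^2+Q(z_\me(r_0)))^{1/2}$, and $\lambda''_\me>0$. Also $\lambda_\mb''>0$ and $\lambda_\mi'<c_*$. This proves (N3).

Suppose that (N2) fails. Let $v$ be the common speed, and let $r_3=r_1+r_2$. The case $\sigma=\mi$ is excluded, because $\lambda_\mi$ is the lowest branch and is strictly subadditive.

Let $\sigma=\mb$. By \eqref{HF}, $\gamma_\sigma r_3=\gamma_\mu r_1+\gamma_\nu r_2$. Since $\gamma_\mb=1$ and $\gamma_\mi,\gamma_\me<1$, this forces $\mu=\nu=\mb$, which contradicts strict subadditivity.

Let $\sigma=\me$. We cannot have $\mu=\nu=\mi$, since $\lambda_\mi(r)<c_*r<\lambda_\me(r)$. So we may assume $\mu\neq\mi$. The function $\lambda_\me(r)-vr$ attains its minimum at $r_3$, and hence
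\[
\lambda_\me(r_3)-vr_3\leq\lambda_\mu(r_1)-vr_1 .
\]
But the left side exceeds the right side by $\lambda_\nu(r_2)-vr_2$, which is positive by \eqref{lam1}.

(ii) Let $B_0\ne0$. The relation $\lambda_\mb(0)=2\lambda_\me(0)$ is a polynomial equation for $B_0$ which fails at $B_0=0$. It excludes finitely many values. The other two conditions fail on semialgebraic sets of $(c_\mi,c_\me)$. It suffices to show that these sets have no interior points in the region $c_*<c_\me$. Otherwise the offending frequencies can be chosen to depend smoothly on $(c_\mi,c_\me)$ in an open set. Multiplying $\mathbf C$ by a constant only rescales $r$, so we may let $c_\mb$ vary as well. For $s\in\{\mi,\me,\mb\}$ we have $\partial\lambda/\partial(c_s^2)=r^2z_s^2/(2\lambda)$, where $z_s$ is a component of the eigenvector.

Suppose that $\lambda'(r)=c_*$ and $\lambda''(r)=0$ on such an open set. Differentiate the first equation in the direction $\mathbf C^2\mapsto\mathbf C^2+t\,\mathrm{Id}$. We obtain $(r^2/\lambda)'=1/c_*$, that is, $(1-rc_*/\lambda)^2=0$. This contradicts \eqref{lam1}.

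Suppose that (N2) fails on such an open set. Let $\lambda_j$ and $z^{(j)}$ be the frequencies and eigenvectors of the three waves. Differentiate $\lambda_3=\lambda_1+\lambda_2$. The derivatives of the $r_j$ cancel, and we obtain
\[
\frac{r_3^2(z^{(3)}_s)^2}{\lambda_3}=\frac{r_1^2(z^{(1)}_s)^2}{\lambda_1}+\frac{r_2^2(z^{(2)}_s)^2}{\lambda_2}\qquad\text{for each }s.
\]
The sum over $s$ is the case of equality in the Cauchy--Schwarz inequality. So the three phase speeds $\lambda_j/r_j$ have a common value $p$. Each branch takes the value $p$ at most once. By (N1), the branch $\mi$ shares no phase speed with the others. Hence $\mu=\nu$ and $r_1=r_2$.

It follows that $z^{(3)}=\mathbf Dz$, where $z=z^{(1)}$ and $\mathbf D$ is diagonal with entries $\pm1$. The equations $Qz^{(j)}=r_j^2(p^2-\mathbf C^2)z^{(j)}$ give $Q\mathbf Dz=4\mathbf DQz$. Pair this identity with $z$, $z_0$ and $\mathbf Dz_0$. We find that $z$, $\mathbf Dz$ and $\mathbf Dz_0$ are mutually $Q$-orthogonal. Since $Q(z),Q(\mathbf Dz)>0$ and $Q$ has rank $2$, we get $\mathbf Dz_0\in\ker Q$. No component of $z_0$ vanishes, so $\mathbf D=\pm\mathrm{Id}$. Then $Qz=0$, a contradiction.
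\end{proof}

\subsection{Resonant sets}

We use the notation of subsection \ref{tri}, and assume that the equilibrium is nondegenerate. If $d=0$ and $v_1=v_2=v_3$, then the sign of $x_j\Lambda_j$ does not depend on $j$. So (N2) says that
\begin{equation}\label{N2}
\Phi=d=0\text{ and }v_1=v_2=v_3\text{ cannot hold together when all }r_j>0.
\end{equation}

\begin{lemma}\label{keyphase}
The inequality \eqref{key} holds.
\end{lemma}

\begin{proof}
By \eqref{SA} it suffices to show, for each fixed $P$, that $\ww^2/(|\Phi|+\Theta)$ is bounded. Suppose not, and take a convergent sequence of triangles along which $(|\Phi|+\Theta)/\ww^2\to0$. In particular $\Phi\to0$ and $\Theta\to0$. We call a wave acoustic if its mode is $\pm\mi$. At small frequencies, $|v_j|\approx1$ for acoustic waves and $|v_j|\approx r_j$ for the others.

\textbf{Case 1: no side tends to $0$.} The limit contradicts \eqref{N2}.

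\textbf{Case 2: only one side, say $r_3$, tends to $0$.} Then $r_1$ and $r_2$ tend to the same $r>0$. Since $\Theta\to0$, the three $v_j$ have the same nonzero limit. So the third wave is acoustic, and this limit is $\pm c_*$. Since $\Phi\to0$, the first two waves lie on the same branch $\lambda$, and $\lambda'(r)=c_*$. By (N3), $|v_1-v_2|\gtrsim|r_1-r_2|$. As $d=r_3-|r_1-r_2|$, we get $\Theta\gtrsim|r_1-r_2|+d=r_3\gtrsim\ww^2$, a contradiction.

\textbf{Case 3: all sides tend to $0$.} Since $\Phi\to0$ and $\lambda_\mb(0)\neq2\lambda_\me(0)$, the number of acoustic waves is $1$ or $3$. If only the third wave is acoustic, then $\Theta\gtrsim r_1+r_2\geq r_3\gtrsim\ww^2$. Suppose that all three are acoustic. If their signs agree, then $|\Phi|\gtrsim\max r_j$. Otherwise, after relabeling,
\[
|\Phi|\geq\lambda_\mi(r_1)+\lambda_\mi(r_2)-\lambda_\mi(r_1+r_2)\gtrsim r_1r_2(r_1+r_2)\gtrsim\ww^2,
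\]
because $\lambda_\mi'''(0)<0$. Each alternative gives a contradiction.
\end{proof}

\begin{lemma}\label{Upslem}
Consider the points with all $r_j>0$ at which $\Phi=\Upsilon=0$.

(i) Those with $d=0$ give finitely many values of $r_1$.

(ii) The set of all the corresponding pairs $(r_2,r_3)$ has empty interior.
\end{lemma}

\begin{proof}
Let $k_j=r_j^2$ and $g_j=\Lambda_j'(r_j)/r_j$. We have $\nabla_{\xi_j}\Phi=g_j\xi_j-g_1\xi_1$ for $j=2,3$. The mixed Hessian is $\nabla^2\Lambda_1(\xi_1)$, with radial eigenvalue $\Lambda_1''$ and angular eigenvalue $g_1$. Therefore
\begin{equation}\label{Upsf}
k_1\Upsilon=g_1(g_2\,\xi_1\cdot\xi_2-g_1k_1)(g_3\,\xi_1\cdot\xi_3-g_1k_1)-\Lambda_1''g_2g_3(\xi_1\wedge\xi_2)^2 .
\end{equation}

(i) If $d=0$, then $\Upsilon=g_1(v_2-v_1)(v_3-v_1)$. By symmetry it suffices to show that the semialgebraic set $\{\Phi=d=0,\ v_1=v_3\}$ is finite. If not, it contains a smooth arc. Along this arc $(v_2-v_1)\,dx_2=0$, and $v_2\neq v_1$ by \eqref{N2}. So $x_2$ is a nonzero constant. By analytic continuation, one of the functions $\lambda_\mu(x)\pm\lambda_\sigma(x+x_2)$ is constant on $\R$. In \eqref{lam2}, the terms of order $x$ force the minus sign and $\lambda_\mu=\lambda_\sigma$. The terms of order $x^{-2}$ then force $x_2=0$, a contradiction.

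(ii) We use the variables $\tau_j=\Lambda_j(r_j)$. Then $k_j=k_j(\tau_j)$ is a root of $\det(k\mathbf C^2+Q-\tau^2)=0$, and
\[
g_j=2/k_j'(\tau_j),\qquad\Lambda_1''=g_1+k_1g_1\,dg_1/d\tau_1 .
\]
The quantities $\xi_1\cdot\xi_2=(k_3-k_1-k_2)/2$, $\xi_1\cdot\xi_3$ and $(\xi_1\wedge\xi_2)^2$ are polynomials in the $k_j$. Suppose that \eqref{Upsf} vanishes on an open subset of the real plane $\tau_1+\tau_2+\tau_3=0$. We continue this identity analytically in the complex plane $\tau_1+\tau_2+\tau_3=0$, avoiding finitely many lines $\tau_j=\mathrm{const}$. A small loop around a generic point of such a line affects only $k_j$. So the identity persists when the $k_j$ are replaced, independently, by any of their continuations.

Near $\tau=\infty$ there are three branches, $k=\tau^2/c^2+O(1)$ with $c\in\{c_\mi,c_\me,c_\mb\}$, and the remainders are analytic in $\tau^{-2}$. Suppose first that all the continuations of $k_1,k_2,k_3$ have the same $c$. Then the three waves lie on the same branch $\lambda$, and $\Phi\neq0$ by strict subadditivity. So we may choose continuations whose speeds $c_1,c_2,c_3$ are not all equal.

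Put $\tau_j=Rt_j$, where $t_1+t_2+t_3=0$ and $t_j\neq0$, and let $R\to\infty$. Then $g_j=c_j^2/\tau_j+O(R^{-3})$ and $\Lambda_1''=O(R^{-3})$. The last term in \eqref{Upsf} is $O(R^{-1})$. On the other hand,
\[
g_2\,\xi_1\cdot\xi_2-g_1k_1=\frac{Rc_2^2}{2t_2}\Big[\frac{(t_1+t_2)^2}{c_3^2}-\frac{t_1^2}{c_1^2}-\frac{t_2^2+2t_1t_2}{c_2^2}\Big]+O(R^{-1}).
\]
The bracket vanishes identically only if $c_1=c_2=c_3$. The same holds for the other factor. So for generic $t_j$ the first term in \eqref{Upsf} has size $R$, a contradiction.
\end{proof}

\end{document}
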